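# On the extensivity of chaos for anharmonic oscillators with random matrix couplings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $N$ classical anharmonic oscillators, coupled through a GOE matrix and started in thermal equilibrium. The dynamics is Hamiltonian and contains no noise. For every polynomial potential of even degree at least four, every coupling strength and every temperature, we show that the sum of the positive finite-time Lyapunov exponents is of order $N$, uniformly for times up to $N^{1/200}$. In particular, the entropy production per particle is positive in the thermodynamic limit. The proof combines free probability with a form of Kotani theory that works at a single energy.

## 1. Introduction

### 1.1. Chaos in large systems, expected and proved

In a Hamiltonian system with many nonlinearly coupled degrees of freedom, a fixed proportion of the Lyapunov exponents is expected to stay away from zero as the system grows. Entropy is then produced at a rate proportional to the number of particles, a property known as *extensive chaos*.

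The question goes back to Ruelle [21], and extensivity was observed numerically in oscillator chains by Livi, Politi and Ruffo [17]. Newman [19] and Eckmann and Wayne [8] computed limiting spectra for models in which the tangent dynamics is a product of independent random matrices. For the true dynamics, Sinai [23] studied the thermodynamic limit in which the size of the system tends to infinity before the time does.

Positivity is a separate problem. It is known for hard balls, where each collision visibly disperses trajectories; see [4]. Without such a mechanism it is difficult even in low dimension. For the standard map, positive metric entropy was established only in 2026, at large parameters [20, 24]. Also in 2026, Clark [5] computed the Lyapunov spectrum of a large dissipative random network by a cavity argument that assumes an exchange of limits. To our knowledge, no positive lower bound in the thermodynamic limit was known for noiseless anharmonic oscillators in equilibrium. We prove one for oscillators with random all-to-all couplings.

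### 1.2. The model and its motivation

We consider the Hamiltonian

$$\mathcal H(q,p)=\sum_{i=1}^N\Big(\frac{p_i^2}{2}+V(q_i)\Big)+\frac12\langle q,Jq\rangle .\tag{1.1}$$

Here $V$ is a real polynomial of degree $2d\ge4$ with positive leading coefficient. The matrix $J$ is symmetric, with independent centered Gaussian entries of variance $\sigma^2(1+\delta_{ij})/N$ for $i\le j$, where $\sigma>0$. Throughout, we condition $J$ on the event $\|J\|\le3\sigma$, whose complement has exponentially small probability.

Given $J$, the initial condition is drawn from the invariant Gibbs measure proportional to $e^{-\beta\mathcal H}$, with $\beta>0$. The symbols $\mathbb P$ and $\mathbb E$ refer to both sources of randomness.

For quartic $V$, this is a standard mean-field model of a glass [16, 2]. Chaos in related random Hamiltonian systems has been studied numerically in [6, 10].

### 1.3. The Lyapunov spectrum

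Linearizing about a trajectory gives

$$y''+(v(t)+J)y=0,\qquad v(t)=\operatorname{diag}(v_i(t)),\quad v_i(t)=V''(q_i(t)).\tag{1.2}$$

Let $\Phi(t,u)$ be the symplectic matrix taking $(y,y')(u)$ to $(y,y')(t)$. We write the singular values of $\Phi(t,0)$ as $e^{\pm t\lambda_j(t)}$, where $\lambda_1(t)\ge\dots\ge\lambda_N(t)\ge0$ are the *finite-time Lyapunov exponents*. By Pesin's formula, the Gibbs average of $\sum_j\lambda_j(t)$ tends to the Kolmogorov–Sinai entropy as $t\to\infty$ with $N$ fixed.

### 1.4. The main result

**Theorem 1.1.** *Fix $V$, $\sigma$ and $\beta$. There are constants $c,C,N_0>0$ and numbers $h_N\in[c,C]$ such that, for $N\ge N_0$ and $1\le t\le N^{1/200}$,*

$$\Big|\,\mathbb E\,\frac1N\sum_{j=1}^N\lambda_j(t)-h_N\Big|\le C\,\frac{\log 2t}{t}.\tag{1.3}$$

*Moreover, for every $\varepsilon>0$ there is $\kappa>0$ such that, for all large $N$ and each $t$ in this range,*

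$$\mathbb P\big[\#\{j:\lambda_j(t)\ge\kappa\}\ge\kappa N\big]\ge1-\varepsilon.\tag{1.4}$$

In particular, the entropy per particle in Sinai's order of limits is positive:

$$\liminf_{t\to\infty}\ \liminf_{N\to\infty}\ \mathbb E\,\frac1N\sum_j\lambda_j(t)>0 .$$

No parameter is assumed small or large, so there is no threshold in temperature or coupling for the onset of chaos. The range of times goes well beyond the scale $\log N$ on which a microscopic perturbation becomes macroscopic. Anharmonicity is necessary, since $\lambda_j(t)=O(1/t)$ if $V''$ is a constant larger than $3\sigma$.

We do not treat the limit $t\to\infty$ at fixed $N$, we do not prove that $h_N$ converges, and our constant $c$ is not effective.

The proof starts from the fact that $J$ has about $N^2$ independent entries, while a piece of trajectory is described by about $N$ numbers. Thus $J$ is asymptotically free from all diagonal matrices at once, including $v(t)$. In the limit, (1.2) becomes a Schrödinger equation in the time variable, at energy zero, with coefficients in a von Neumann algebra.

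Kotani's theory [14, 15] draws conclusions from vanishing exponents only at almost every energy. The semicircular term makes the density of states bounded, and this lets us work at energy zero. Vanishing exponents then have two consequences: transport along the time axis is ballistic, and the response of an oscillator to a kick decays. By the fluctuation–dissipation relation, the second consequence prevents the potential from recurring. A potential that does not recur mixes all frequencies, which rules out ballistic transport.

Section 2 states the main estimates and deduces Theorem 1.1. Section 3 contains the random matrix estimates, and Section 4 identifies the limit $N\to\infty$. Section 5 studies the resolvent of the limiting equation, and Section 6 proves positivity.

## 2. The main estimates and the proof of Theorem 1.1

Constants may depend on $V,\sigma,\beta$, and $N$ is always large. We use the standard inequalities for noncommutative $L^p$ spaces and singular numbers [9]. The Fuglede–Kadison determinant [11] is denoted by $\Delta(x)=\exp\tau(\log|x|)$.

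### 2.1. Moments and truncation

**Lemma 2.1.** *We have $\mathbb E\exp(|q_1|^{2d-1})\le C$.*

*Proof.* Comparison with product measures bounds the Gibbs averages of $e^{|q|^2}$ and $e^{2|q_1|^{2d-1}}$ by $e^{CN}$. By Cauchy–Schwarz, the region $|q|^2>KN$ contributes at most $1$ if $K$ is large.

Let $\langle\cdot\rangle'$ be the Gibbs average for $q'=(q_2,\dots,q_N)$ with the first oscillator removed, and put $b=\sum_{j\ge2}J_{1j}q_j$. The remaining region contributes at most

$$\frac{\int e^{|x|^{2d-1}-\beta V(x)+3\beta\sigma x^2/2}\,\langle e^{-\beta xb}1_{|q'|^2\le KN}\rangle'\,dx}{\int_{-1}^1e^{-\beta V(x)-3\beta\sigma x^2/2}\,\langle e^{-\beta xb}\rangle'\,dx}.$$

The denominator is bounded below because $\cosh\ge1$. Remove the conditioning on $J$, at the cost of a factor $2$, and integrate over the $J_{1j}$. The bracket in the numerator becomes at most $e^{\beta^2\sigma^2Kx^2/2}$, so the integral is bounded. ∎

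By invariance, $e^{|v_i(t)|}$ and all powers of $q_i(t),p_i(t)$ have bounded expectations. Put

$$S_N(u,t)=\tfrac1N\operatorname{tr}\log^+|\Phi(t,u)|,\qquad S_N(t)=S_N(0,t)=\tfrac tN\textstyle\sum_j\lambda_j(t).$$

This quantity is subadditive in the time interval. So is the Euclidean norm of the logarithms of the singular values, which is therefore bounded by the time integral of the Hilbert–Schmidt norm of the generator. Hence

$$\mathbb E\,\tfrac1N\textstyle\sum_j\lambda_j(t)^2\le C,\qquad \mathbb E|S_N(t)-S_N(t')|\le C|t-t'|.\tag{2.1}$$

We write $v^\Lambda=\max(-\Lambda,\min(v,\Lambda))$. The next lemma applies to random matrices with the trace $\mathbb E\frac1N\operatorname{tr}$, and also to the algebra of Section 2.2.

**Lemma 2.2.** *In a tracial probability space, let $v(t)$ and $s$ be self-adjoint, with $\sup_t\tau(e^{|v(t)|})<\infty$ and $\|s\|\le3\sigma$. For $|z|\le1$, let $\Phi_z^\Lambda(t,u)$ be the transfer matrix of $y''+(v^\Lambda+s+z)y=0$, and put $T=|t-u|$. Then $\Phi_0^\Lambda$ has an $L^2$ limit $\Phi$ as $\Lambda\to\infty$, and*

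$$\|\Phi^\Lambda_z(t,u)\|_p\le e^{C_p(1+T^2)},\qquad\|\Phi^\Lambda_z(t,u)-\Phi(t,u)\|_2\le e^{C(1+T^2)}\big(e^{-\Lambda/12}+|z|\big).$$

*Proof.* Expand about the equation $y''=0$. Since $\|v(t)\|_p\le Cp$, Hölder's inequality bounds the $n$-th term in $L^p$ by $(1+T)^2T^{2n-1}(Cnp)^n/(2n-1)!$. Summing gives the first estimate. The second follows from Duhamel's formula, with all three factors in $L^6$, since $\|v-v^\Lambda\|_6\le Ce^{-\Lambda/12}$. ∎

We will combine this with the fact that $x\mapsto\tau(\log^+|x|)$ is Lipschitz on $L^2$.

### 2.2. The free tangent equation

Let $\mu$ be a probability measure on the path space $\Omega=C^1(\mathbb R)$. Denote its expectation by $\mathbf E$, and put $v(t)=V''(q(t))$. On

$$\mathfrak h=\bigoplus_{n\ge0}L^2(\Omega^{n+1},\mu^{\otimes(n+1)}),$$

let $L^\infty(\Omega)$ act by multiplication in the first variable. Define $\ell x=1\otimes x$ and $s=\sigma(\ell+\ell^*)$. Let $\mathcal M$ be the von Neumann algebra generated by $L^\infty(\Omega)$ and $s$, and let $\tau$ be the state given by the vector $1\in L^2(\Omega)$.

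This is the usual Fock model of a semicircular element free from $L^\infty(\Omega)$; see [22]. The state $\tau$ is a faithful trace, $\mathfrak h=L^2(\mathcal M)$, and the projection $P_0$ onto the summand $n=0$ is the conditional expectation onto $L^\infty(\Omega)$.

Let $\Phi(t,u)$ be the transfer matrix of $y''+(v(t)+s)y=0$, given by Lemma 2.2. Here and for finite $N$, we denote the upper right block of $\Phi$ by $R$. Set

$$S(t;\mu)=(\operatorname{tr}\otimes\tau)\log^+|\Phi(t,0)|,\qquad h(\mu)=\inf_{t>0}\frac{S(t;\mu)}t,\qquad r(t)=\mathbf E|P_0R(t,0)|.$$

Lyapunov exponents in finite von Neumann algebras are studied in [7, 3].

**Definition 2.3.** We call $\mu$ *admissible* if:

1. it is invariant under time shifts;
2. $e^{|v(0)|}$ and all powers of $q(0),q'(0)$ are integrable, and $\mu(q'(0)\neq0)>0$;
3. for every $f\in C_c^\infty(\mathbb R)$, the function $c_f(t)=\mathbf E f(q(t))f(q(0))$ satisfies $\beta|c_f'(t)|\le\|f'\|_\infty^2\,r(t)$ for $t\ge0$.

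### 2.3. The main estimates

The first estimate, proved in Section 3, passes from bounded times to polynomial times.

**Proposition 2.4 (Almost additivity).** *If $t,t'\ge0$ and $t+t'\le N^{1/200}$, then*

$$0\le\mathbb E\big[S_N(t)+S_N(t')-S_N(t+t')\big]\le C\log(2+t+t').$$

The second, proved in Section 4, concerns the empirical measure $\mu_N=\frac1N\sum_i\delta_{q_i(\cdot)}$.

**Proposition 2.5 (The thermodynamic limit).** *The sequence $\mu_N$ is tight. If it converges in law to a random measure $\mu$ along a subsequence, then $\mu$ is almost surely admissible, and $S_N(t)\to S(t;\mu)$ in law along that subsequence for each fixed $t$.*

The third is the main step, and occupies Sections 5 and 6.

**Proposition 2.6 (Positivity).** *If $\mu$ is admissible, then $h(\mu)>0$.*

### 2.4. Proof of Theorem 1.1

Put $T_N=N^{1/200}$, $h_N=\mathbb ES_N(T_N)/T_N$ and $u(t)=\mathbb ES_N(t)-h_Nt$. By (2.1), $h_N\le C$.

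For $t_j=2^{-j}T_N\ge1$, summing Proposition 2.4 over dyadic scales gives $|u(t_j)|\le C\log2t_j$. Let $U=\sup_{[0,t_j]}|u|$. If $t\le t_j/2$, then $2|u(t)|\le U+C\log 2t_j$. If $t_j/2<t\le t_j$, then $|u(t)|\le|u(t_j-t)|+C\log2t_j$. Hence $U\le U/2+C\log2t_j$, which proves (1.3).

Every subsequence has a further subsequence along which $\mu_N\to\mu$ in law. Along it, (1.3) and Proposition 2.5 give, for fixed $t$,

$$\liminf h_N\ge\mathbb E\,h(\mu)-Ct^{-1}\log2t.$$

Letting $t\to\infty$ and applying Proposition 2.6, we conclude that $\liminf_Nh_N>0$.

For (1.4), the first bound in (2.1) and the Paley–Zygmund inequality reduce the claim to a lower bound on $S_N(t)/t$ in probability. If that bound fails, there are $\varepsilon>0$, $N_k\to\infty$ and $t_k\in[1,T_{N_k}]$ with $\mathbb P[S_{N_k}(t_k)\le t_k/k]\ge\varepsilon$.

We may assume $\mu_{N_k}\to\mu$ in law. Choose $\kappa>0$ with $\mathbb P[h(\mu)\le2\kappa]\le\varepsilon/8$. For each fixed $t_*>0$,

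$$\limsup_k\mathbb P[S_{N_k}(t_*)\le2\kappa t_*]\le\varepsilon/8.\tag{2.2}$$

Together with (2.1), this excludes a finite limit point of $t_k$. So $t_k\to\infty$.

Divide $[0,t_k]$ into intervals of length $t_*$ and a remainder. Let $t_kZ_k$ be the sum of $S_{N_k}$ over these intervals. By invariance, (2.2) and Markov's inequality, $Z_k\ge\kappa-o(1)$ with probability at least $1-\varepsilon/3$. The difference $Z_k-S_{N_k}(t_k)/t_k$ is nonnegative, and by (1.3) its mean is at most $Ct_*^{-1}\log2t_*+o(1)$. For large $t_*$ this is a contradiction. ∎

## 3. Random matrix estimates

The conditioned GOE is a Gaussian measure restricted to a convex set, so it retains Gaussian concentration [26]. If $\|\nabla f\|_{HS}\le b$ on that set, then

$$\mathbb P[|f(J)-\mathbb Ef(J)|>\varepsilon]\le2e^{-cN\varepsilon^2/b^2}.\tag{3.1}$$

### 3.1. Uniform freeness

Statements of the following kind go back to Voiculescu [25].

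**Lemma 3.1.** *Let $s$ be semicircular of variance $\sigma^2$ and free from the diagonal matrices. For fixed $k$,*

$$\sup\big|\tfrac1N\operatorname{tr}(D_0JD_1\cdots JD_k)-\tau(D_0sD_1\cdots sD_k)\big|\to0$$

*in probability, where the supremum is over all real diagonal contractions $D_0,\dots,D_k$.*

*Proof.* For deterministic $D_j$, Wick's formula shows that the difference has mean $O(1/N)$, uniformly; the effect of the conditioning is exponentially small. By (3.1), with $b=CN^{-1/2}$, a deviation $\varepsilon$ has probability at most $2e^{-c\varepsilon^2N^2}$. The tuples $(D_j)$ have an $\varepsilon$-net in operator norm of size $(3/\varepsilon)^{(k+1)N}$, so a union bound applies. ∎

### 3.2. Counting small eigenvalues

Let $T\ge2$, and let $w(t)$ be a real diagonal matrix with $\|w(t)\|\le T^3+1$. Consider $L_w=-\partial_t^2-w-J$ on $L^2([0,T])\otimes\mathbb R^N$ with Dirichlet conditions. Denote its eigenvalues by $E_j$, and put $n_w(\eta)=\#\{j:|E_j|\le\eta\}$. With $A=T^3+1+3\sigma$, the min-max principle gives

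$$\#\{j:E_j\le E\}\le NT\sqrt{E+A}\qquad(E\ge0).\tag{3.2}$$

We first prove a weak Wegner estimate. A similar use of integration by parts in free probability appears in [1].

**Lemma 3.2.** *If $w$ is deterministic and $1/N\le\eta\le1/2$, then $\mathbb E\,n_w(\eta)\le CNT^{5/2}\sqrt\eta$.*

*Proof.* In this proof $J$ is unconditioned. Write $J=\sigma N^{-1/2}\sum_\alpha g_\alpha B_\alpha$, where the $g_\alpha$ are independent standard Gaussians and the symmetric matrices $B_\alpha$ satisfy $\sum_\alpha B_\alpha XB_\alpha=(\operatorname{tr}X)1+X^{\mathsf T}$.

Take a smooth nonincreasing $F$ that equals $1$ below $-2\eta$, vanishes above $2\eta$, and has $F'\le-1/(5\eta)$ on $[-\eta,\eta]$. Let $\psi_j$ be the eigenfunctions and $\Pi$ the spectral projection onto $[-\eta,\eta]$. Gaussian integration by parts gives

$$\mathbb E\operatorname{tr}JF(L_w)=\frac{\sigma^2}N\,\mathbb E\sum_{\alpha,j,k}\frac{F(E_k)-F(E_j)}{E_j-E_k}|\langle\psi_j,B_\alpha\psi_k\rangle|^2\ge\frac{\sigma^2}{5N\eta}\,\mathbb E\sum_\alpha\|\Pi B_\alpha\Pi\|_{HS}^2 .$$

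The left side is at most $CNT^{5/2}$, by (3.2) with $\|J\|$ in place of $3\sigma$.

Let $\operatorname{tr}_N$ and $\mathsf T$ denote the partial trace and partial transpose on $\mathbb R^N$, and put $n=n_w(\eta)$. Then

$$\sum_\alpha\|\Pi B_\alpha\Pi\|_{HS}^2=\|\operatorname{tr}_N\Pi\|_{HS}^2+\operatorname{tr}(\Pi^{\mathsf T}\Pi)\ge\|\operatorname{tr}_N\Pi\|_{HS}^2-n.$$

When $\|J\|\le3\sigma$, the eigenfunctions in question satisfy $\|\psi_j'\|^2\le A+1$. Half of their mass therefore lies in the first $CT^{5/2}$ sine modes, so $\|\operatorname{tr}_N\Pi\|_{HS}^2\ge cn^2T^{-5/2}$. It follows that $\mathbb E[n^2;\|J\|\le3\sigma]\le CN^2T^5(\eta+1/N)$. ∎

**Lemma 3.3.** *Let $2\le T\le N^{1/200}$, and let $w=v^{T^3}$ be the truncated potential of the trajectory. With probability at least $1-C/N$, we have $n_w(T^{-14})\le CNT^{-9/2}$.*

*Proof.* Put $\eta=T^{-14}$. Let $0\le\varphi\le1$ equal $1$ on $[-2\eta,2\eta]$, vanish outside $[-3\eta,3\eta]$, and satisfy $|\varphi'|\le C/\eta$. For a deterministic potential $\tilde w$, put $f(J)=\frac1N\operatorname{tr}\varphi(L_{\tilde w})$. Lemma 3.2 gives $\mathbb Ef\le CT^{-9/2}$.

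We have $|\varphi'(L_{\tilde w})|\le CA\eta^{-1}(1-\partial_t^2)^{-1}$. The partial trace of $\varphi'(L_{\tilde w})$ over $L^2([0,T])$ thus has operator norm at most $CT^{18}$, and $\|\nabla f\|_{HS}\le CT^{18}N^{-1/2}$. By (3.1), $f\le CT^{-9/2}$ outside an event of probability $2\exp(-cN^2T^{-45})$.

By Lemma 2.1 and Markov's inequality with tenth moments, $\int_0^T|v_i'|^2\le N^{1/4}$ for all $i$, with probability at least $1-C/N$. On this event, $w$ is uniformly within $\eta$ of a step potential $\tilde w$ with steps of length $\eta^2N^{-1/4}/4$ and entries in $\eta\mathbb Z$. There are at most $\exp(CN^{5/4}T^{30})$ such potentials. Since $n_w(\eta)\le n_{\tilde w}(2\eta)$, a union bound completes the proof. ∎

### 3.3. Gluing two time intervals

The next lemma is deterministic. It plays the role that the avalanche principle has in [12]. We write $S^w$ for $S_N$ with $v$ replaced by $w$.

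**Lemma 3.4.** *Let $1\le t\le T-1$, and suppose $n_w(T^{-14})\le CNT^{-9/2}$. Then*

$$S^w(0,T)\ge S^w(0,t)+S^w(t,T)-C'\log T.$$

*Proof.* Consider $y''+(w+J+z)y=0$. Let $B(z)$ be the matrix taking $y'(0)$ to $y(T)$ when $y(0)=0$. Its determinant is entire of order at most $1/2$, with zeros $E_j$. Hence $\delta(\eta)=\frac1N\log|\det B(i\eta)|$ satisfies

$$\eta\,\delta'(\eta)=\frac1N\sum_j\frac{\eta^2}{\eta^2+E_j^2}.$$

The right side increases with $\eta$. At $\eta_0=T^{-28}$ it is at most $CT^{-9/2}$, by the hypothesis and (3.2).

For $\eta_1=e^{-CT^4}$, the transfer matrices at $z=i\eta_1$ and $z=0$ differ by at most $1$ in norm. Therefore $\delta(\eta_1)\le S^w(0,T)+\log2$, and integrating from $\eta_1$ to $\eta_0$ gives

$$\delta(\eta_0)\le S^w(0,T)+C.\tag{3.3}$$

To bound $\delta(\eta_0)$ from below, use the coordinates $y_\pm=y\pm iy'$. Write the transfer matrix on $[0,t]$ as $\begin{pmatrix}\mathfrak a&\mathfrak c\\ \mathfrak b&\mathfrak d\end{pmatrix}$, and use primes for $[t,T]$. The form $|y_+|^2-|y_-|^2$ has derivative $4\operatorname{Im}z\,|y|^2$.

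In particular, $\det\mathfrak a(z)$ has no zeros with $\operatorname{Im}z\ge0$. By its product expansion, $|\det\mathfrak a(i\eta)|$ increases with $\eta$. The symplectic singular value decomposition shows that $|\det\mathfrak a(0)|$ is the product of $\cosh\log s_j$ over the $N$ largest singular values $s_j$. Thus

$$\tfrac1N\log|\det\mathfrak a(i\eta_0)|\ge S^w(0,t)-\log2,\tag{3.4}$$

and likewise for $\mathfrak a'$.

Now take $z=i\eta_0$. Near each endpoint, $y$ is almost affine on an interval of length $cA^{-1/2}$. So, across either time interval, the form increases by at least $\theta(|y_+|^2+|y_-|^2)$, evaluated at either endpoint, where $\theta=c\eta_0A^{-3/2}$.

Apply this to the solutions with $y_+(t)=0$ or $y(0)=0$ on the first interval, and with $y_-(t)=0$ or $y(T)=0$ on the second. It shows that

$$\mathfrak a^{-1}\mathfrak c,\qquad \mathfrak r=(\mathfrak b-\mathfrak d)(\mathfrak a-\mathfrak c)^{-1},\qquad\mathfrak b'\mathfrak a'^{-1},\qquad \mathfrak r'=(\mathfrak a'+\mathfrak b')^{-1}(\mathfrak c'+\mathfrak d')$$

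all have norm at most $\sqrt{1-\theta}$. Multiplying the two transfer matrices gives

$$B=\tfrac i2\,(1+\mathfrak b'\mathfrak a'^{-1})\,\mathfrak a'\,(1+\mathfrak r'\mathfrak r)\,\mathfrak a\,(1-\mathfrak a^{-1}\mathfrak c).$$

Each bracket has determinant at least $(\theta/2)^N$ in modulus. Combining this with (3.3) and (3.4) proves the lemma. ∎

*Proof of Proposition 2.4.* The lower bound is subadditivity together with invariance. If $\min(t,t')\le1$, the upper bound follows from (2.1).

Otherwise put $T=t+t'$. By Lemma 2.2, replacing $v$ by $v^{T^3}$ changes each expectation by at most $Ce^{CT^2-T^3/12}\le C'$. Now apply Lemmas 3.3 and 3.4. The exceptional event contributes at most $CT^4/N$. ∎

## 4. The limiting trajectories

In this section we prove Proposition 2.5.

*Tightness.* The mean of $\mu_N$ is the law of $q_1(\cdot)$. By Lemma 2.1, exchangeability and the bound $|Jq|\le3\sigma|q|$, the second moments of $q_1,q_1',q_1''$ are bounded uniformly in $N$ and $t$. This gives tightness in $C^1(\mathbb R)$.

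Let $\mu$ be a limit in law. Condition 2 of Definition 2.3 follows from Fatou's lemma and from the law of large numbers for the Gaussian variables $p_i(0)$.

*Integration by parts.* Fix $g\in C_c^\infty(\mathbb R^k)$ and times $t_1,\dots,t_k$. Write $g_i=g(q_i(t_1),\dots,q_i(t_k))$, and similarly for derivatives of $g$. We claim that, for each $l$,

$$\Big\|\frac1N\sum_i\Big(\beta p_i(t_l)g_i-\sum_{l'}(\partial_{l'}g)_i\,R_{ii}(t_{l'},t_l)\Big)\Big\|_{L^2(\mathbb P)}\le CN^{-1/2}.\tag{4.1}$$

By invariance we may take $t_l=0$. Regard $F=(g_i)_{i\le N}$ as a vector field in the Gaussian variable $p(0)$. The sum in (4.1) is $\beta\langle p,F\rangle-\operatorname{div}F$. Its second moment equals $\beta\,\mathbb E|F|^2+\mathbb E\operatorname{tr}(DF)^2$, which is $O(N)$ by Lemma 2.2. This proves the claim.

*Stationarity.* Symplecticity gives $R_{ii}(t,u)=-R_{ii}(u,t)$. Apply (4.1) to $\partial_lg$ and sum over $l$. The terms containing $R$ cancel, so

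$$\frac d{dt}\int g(q(t_1+t),\dots,q(t_k+t))\,d\mu_N=O(N^{-1/2})$$

in $L^2(\mathbb P)$, uniformly in $t$. Using countably many $g$ and rational times, we see that $\mu$ is almost surely shift invariant.

*Convergence of the tangent dynamics.* Let $F$ be bounded and continuous on $\Omega$. We claim that, in law,

$$\Big(\mu_N,\ S_N(t),\ \tfrac1N\textstyle\sum_iF(q_i)R_{ii}(t,0)\Big)\to\big(\mu,\ S(t;\mu),\ \tau(FR(t,0))\big).\tag{4.2}$$

By Lemma 2.2 it suffices to treat $v^\Lambda$ for fixed $\Lambda$. The Dyson series then converges uniformly in operator norm, and $\log^+|\Phi|$ is a uniform limit of polynomials in $\Phi^*\Phi$. This reduces (4.2) to traces of words in $J$ and in diagonal matrices whose entries are bounded continuous functions of the paths. By Lemma 3.1, these traces are asymptotic to their values in the free model built on $\mu_N$. Those values are polynomials in integrals of bounded continuous functions against $\mu_N$, so (4.2) follows.

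*The fluctuation–dissipation relation.* Apply (4.1) with $g_i=f'(q_i(0))f(q_i(t))$ and $t_l=0$. By (4.2) and the uniform integrability of $p_1(0)$, almost surely

$$\beta\,\mathbf E\big[q'(0)f'(q(0))f(q(t))\big]=\tau\big(f'(q(0))f'(q(t))R(t,0)\big).$$

By density and continuity, this holds for all $f$ and $t$ simultaneously. Stationarity identifies the left side with $-\beta c_f'(t)$, which gives condition 3. ∎

## 5. The resolvent of the free tangent equation

Fix an admissible $\mu$, a level $\Lambda$, and $z=i\eta$ with $0<\eta\le1$. In this section $v$ stands for $v^\Lambda$. From now on constants may depend on $\mu$, but not on $\Lambda$ or $\eta$. On $L^2(\mathbb R;\mathfrak h)$, put

$$\xi=-i\partial_t,\qquad G=(\xi^2-v(t)-s-z)^{-1},\qquad\Gamma=\operatorname{Im}G=\eta G^*G.$$

Time shifts induce trace-preserving automorphisms $\alpha_t$ of $\mathcal M$ that fix $s$. The operator $G$ belongs to the crossed product $\mathcal M\rtimes\mathbb R$, whose trace satisfies

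$$\|X\|_2^2=\operatorname{Tr}X^*X=\int\tau|X(t,0)|^2\,dt$$

in terms of the kernel of $X$.

The compression $\langle X\rangle$ of $X$ to $L^2(\mathbb R)\otimes1$ is a Fourier multiplier, and $\operatorname{Tr}X=\frac1{2\pi}\int\langle X\rangle\,d\xi$. We identify multipliers with their symbols. The subalgebra $L^\infty(\Omega)\rtimes\mathbb R$ consists of stationary random operators on $L^2(\mathbb R)$. On it, $\langle X\rangle=\mathbf EX$ and $\|X\|_2^2=\mathbf E\|1_{[0,1]}X\|_{HS}^2$.

### 5.1. The Dyson equation

Define

$$m=\langle G\rangle,\qquad\rho=\operatorname{Im}m,\qquad\zeta=z+\sigma^2m,\qquad w=\eta+\sigma^2\rho,\qquad g=(\xi^2-v-\zeta)^{-1}.$$

The following self-consistent structure is familiar from Anderson models with free disorder [18].

**Lemma 5.1.** *We have $P_0GP_0=g$ and $m=\mathbf Eg$. For every bounded multiplier $a$,*

$$\langle G^*aG\rangle=\mathbf E\big[g^*(a+\sigma^2\langle G^*aG\rangle)g\big].\tag{5.1}$$

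*Further, $m$ is even, $|m|\le1/\sigma$, and*

$$\operatorname{Im}g=gwg^*=g^*wg\le w^{-1}.\tag{5.2}$$

*Proof.* Splitting off the last variable gives $\mathfrak h=L^2(\Omega)\oplus(\mathfrak h\otimes L^2(\Omega))$. On the second summand, $\xi^2-v-s$ compresses to a copy of itself tensored with the identity. Schur's formula gives, for $\varphi\in L^2(\mathbb R\times\Omega)$,

$$G\varphi=g\varphi\oplus\sigma(G\otimes1)(1\otimes g\varphi).$$

This proves the first three identities. Complex conjugation exchanges $G$ and $G^*$ and reverses $\xi$, so $m$ is even.

The equalities in (5.2) follow from the resolvent identity. They show that $X=w^{1/2}gw^{1/2}$ satisfies $\operatorname{Im}X=XX^*=X^*X$. Thus $\|X\|\le1$, which is the inequality in (5.2). Finally, $\rho=\mathbf E[g^*wg]\ge|m|^2(\eta+\sigma^2\rho)$ gives $|m|\le1/\sigma$. ∎

### 5.2. The density of states

**Lemma 5.2.** *We have $\int\rho\,d\xi\le C$, and $\int_{|\xi|>K}\xi^2\rho\,d\xi\le C/K$ for $K\ge1$.*

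*Proof.* Let $\varphi\in L^2(\mathbb R)$ be a deterministic unit vector and $e\subset\Omega$ an event. Split $\varphi$ in frequency according to whether $\rho>\delta$. Using (5.2) on the first piece and $\mathbf E\operatorname{Im}g=\rho$ on the second, and then optimizing in $\delta$, we get

$$\mathbf E\big[1_e\langle\varphi,\operatorname{Im}g\,\varphi\rangle\big]\le\inf_{\delta>0}2\Big(\frac{\mu(e)}{\sigma^2\delta}+\delta\Big)\le C\mu(e)^{1/2}.\tag{5.3}$$

Put $Z=gw^{1/2}$ and $Z_0=(1+\xi^2)^{-1}w^{1/2}$. Then $ZZ^*=\operatorname{Im}g$, $\|Z_0\|_2\le C$, and

$$\xi^2(Z-Z_0)=(v+\zeta)Z+Z_0.\tag{5.4}$$

Write $|X|_I=\|1_IX\|_{HS}$, where $I=[0,1]$. The quantity $\mathbf E|Z|_I^2=\operatorname{Tr}\rho$ is finite because $v$ is bounded.

Let $\Pi_k$ be the projection onto functions that are affine on each of $k$ equal subintervals of $I$. It has rank $2k$, and $\|y-\Pi_ky\|_{L^2(I)}\le k^{-2}\|y''\|_{L^2(I)}$. Choose the random integer

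$$k=\max\big(k_0,\lceil(2\sup\nolimits_I|V''(q)|)^{1/2}\rceil\big).$$

It has moments of all orders, by admissibility. Apply the approximation bound to $Z-Z_0$, use (5.4), and absorb the term containing $v$. This gives

$$|Z|_I\le2|\Pi_kZ|_I+2k^{-2}|\zeta Z|_I+C.\tag{5.5}$$

By (5.3),

$$\mathbf E\,k^4|\Pi_kZ|_I^2\le C\sum_jj^5\mu(k=j)^{1/2}\le C(k_0).$$

Also $\mathbf E|\zeta Z|_I^2\le C\operatorname{Tr}\rho$. For a large fixed $k_0$, (5.5) therefore gives $\operatorname{Tr}\rho\le C$.

Multiplying (5.5) by $k^2$ now gives $\|vZ\|_2\le C$, and hence $\|\xi^2(Z-Z_0)\|_2\le C$. Thus

$$\operatorname{Tr}(1_{|\xi|>K}\xi^2\rho)=\|1_{|\xi|>K}\xi Z\|_2^2\le CK^{-2}+CK^{-1}.\qquad∎$$

### 5.3. Weyl functions

The equation $y''+(v+s+z)y=0$ has unique $\mathcal M$-valued solutions $\psi_\pm(t;z)$ on $\pm t\ge0$ that are square integrable and equal $1$ at $t=0$. They are constructed from the half-line Dirichlet resolvents. Put $M_\pm=\pm\psi_\pm'(0)$ and $W=M_++M_-$. Green's identity gives

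$$Y_\pm:=\operatorname{Im}M_\pm=\eta\int_{\pm t>0}\psi_\pm^*\psi_\pm\,dt,\qquad M_\pm(\bar z)=M_\pm(z)^*,\qquad G(t,0)=-\psi_\pm(t)W^{-1},\tag{5.6}$$

the last for $\pm t\ge0$. In particular, $Y_\pm$ and $W$ are invertible.

Write $M_\pm(t)=\alpha_t(M_\pm)$, and similarly for $Y_\pm$ and $W$. By uniqueness, $\psi_\pm'=\pm M_\pm(t)\psi_\pm$. Hence

$$M_\pm'=\mp(M_\pm^2+v+s+z).\tag{5.7}$$

Define $\gamma(\eta)=-\operatorname{Re}\tau(M_+)$, so that $\Delta(\psi_+(t))=e^{-\gamma t}$. The next identities are the counterparts of those of Johnson–Moser, Kotani and Kotani–Simon [13, 14, 15].

**Lemma 5.3.** *We have $\tau(Y_\pm^{-1})=2\gamma/\eta$ and $\gamma'(\eta)=\operatorname{Tr}\rho$. Moreover, for every $t>0$,*

$$\gamma(0+)\le t^{-1}(\operatorname{tr}\otimes\tau)\log^+|\Phi_0^\Lambda(t,0)|.$$

*Proof.* From (5.7),

$$Y_\pm'=\mp(\eta+M_\pm Y_\pm+Y_\pm M_\pm^*),\qquad W'=W^2-WM_+-M_+W.$$

The determinants of $Y_\pm(t)$ and $W(t)$ do not depend on $t$. Differentiating their logarithms gives $\eta\,\tau(Y_\pm^{-1})=-2\operatorname{Re}\tau(M_\pm)$ and $\operatorname{Re}\tau(M_+)=\operatorname{Re}\tau(M_-)$.

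Next, $\dot M=\partial_zM_+$ satisfies $\dot M'=-1-M_+\dot M-\dot MM_+$. Therefore

$$0=\frac d{dt}\tau(W^{-1}\dot M)=-\tau(\dot M)-\tau(W^{-1}).$$

It follows that $\gamma'=\operatorname{Im}\tau(G(0,0))=\operatorname{Tr}\Gamma=\operatorname{Tr}\rho$.

Finally, consider the isometries $\Xi_t=\binom1{M_+(t)}(1+|M_+(t)|^2)^{-1/2}$. We have

$$\Xi_0^*\,\Phi_z^\Lambda(t,0)^{-1}\,\Xi_t=(1+|M_+(0)|^2)^{1/2}\,\psi_+(t)^{-1}\,(1+|M_+(t)|^2)^{-1/2}.$$

The right side has determinant $e^{\gamma t}$. Compression decreases singular numbers, so $\gamma t\le(\operatorname{tr}\otimes\tau)\log^+|\Phi_z^\Lambda(t,0)^{-1}|$. Let $\eta\to0$, and use that a symplectic matrix and its inverse have the same singular numbers. ∎

## 6. Positivity of the limiting growth rate

In this section we prove Proposition 2.6. Suppose that $h(\mu)=0$.

By Lemmas 2.2 and 5.3, $\gamma(0+)\to0$ as $\Lambda\to\infty$. By Lemmas 5.2 and 5.3, $\gamma(\eta)\le\gamma(0+)+C\eta$. We can therefore choose sequences $\Lambda_k\to\infty$ and $\eta_k\to0$ along which

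$$\gamma\le C\eta,\qquad\tau(Y_\pm^{-1})\le C.\tag{6.1}$$

We work along these sequences and usually omit the index. We again write $v$ for the untruncated potential and $v^\Lambda$ for its truncation.

### 6.1. Ballistic transport

**Lemma 6.1.** *There is a fixed real odd $a\in C_c^\infty(\mathbb R)$ such that the multiplier $n=\eta\langle G^*aG\rangle$ satisfies $\operatorname{Tr}(\xi n)\ge c>0$ for large $k$.*

*Proof.* We first bound $\Delta(W)$. Put $y(t)=\psi_+(t)Y_+^{-1/2}$. By (5.6), $y(t)^*Y_+(t)y(t)\le1$ for $t\ge0$. Hence $\|y(t)\|_2^2\le\tau(Y_+^{-1})\le C$. The equation gives $\|y''(t)\|_1\le C$, and Taylor's formula on $[0,1]$ then gives

$$\|M_+Y_+^{-1/2}\|_1=\|y'(0)\|_1\le C.$$

Since $M_+Y_+^{-1}M_+^*\ge Y_+$, we also have $\|Y_+^{1/2}\|_1\le C$. By Hölder's inequality, $\tau|M_+|^{1/2}\le C$, and the same holds for $M_-$. Consequently,

$$\Delta(W)^{1/2}\le\tau|W|^{1/2}\le\tau|M_+|^{1/2}+\tau|M_-|^{1/2}\le C.$$

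Jensen's inequality and (5.6) now give $\tau|G(t,0)|^2\ge ce^{-2\gamma t}$ for $t\ge0$.

For real multipliers, define the positive semidefinite form $\mathcal Q(a,b)=\eta\operatorname{Tr}(a\Gamma b\Gamma)$. Since $\eta\Gamma\le1$, it satisfies $\mathcal Q(a,a)\le\operatorname{Tr}(a^2\rho)$. From $[t,G]=-2iG\xi G$ and (6.1), we obtain

$$\mathcal Q(\xi,\xi)=\eta^3\|G\xi G\|_2^2=\frac{\eta^3}4\int t^2\,\tau|G(t,0)|^2\,dt\ge c.$$

Take $a=\xi\chi(\xi/K)$, where $\chi$ is an even cutoff equal to $1$ near $0$. By Lemma 5.2 and Cauchy–Schwarz, $\mathcal Q(a,\xi)\ge c/2$ for a large fixed $K$.

Now expand $\Gamma=(G-G^*)/2i$ in $\mathcal Q(a,\xi)$. The two mixed terms are equal, by complex conjugation. This yields

$$\mathcal Q(a,\xi)=\tfrac12\operatorname{Tr}(\xi n)-\tfrac\eta2\operatorname{Re}\operatorname{Tr}(aG\xi G).$$

The commutator identity gives $\langle G\xi G\rangle=-\frac12\partial_\xi m$. Hence $\operatorname{Tr}(aG\xi G)=\frac12\operatorname{Tr}(a'm)=O(1)$, and the lemma follows. ∎

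### 6.2. The potential does not recur

**Lemma 6.2.** *We have $\liminf_{|t|\to\infty}\mathbf E|v(t)-v(0)|^2>0$.*

*Proof.* We first show that the response $r$ decays. For $\pm t\ge0$, define

$$U(t)=\pm\big(\psi_\pm(t;z)-\psi_\pm(t;\bar z)\big)(2iY_\pm)^{-1},\qquad\varphi(t)=\pm\sqrt\eta\,\psi_\pm(t;\bar z)Y_\pm^{-1}.$$

Then $U(0)=0$ and $U'(0\pm)=1$, and substitution in the equation shows that $U=\sqrt\eta\,G\varphi$. By (5.6) and (6.1),

$$\|\varphi\|_{L^2(\mathbb R;\mathfrak h)}^2=\tau(Y_+^{-1})+\tau(Y_-^{-1})\le C.$$

Duhamel's formula gives

$$U(t)=R_z^\Lambda(t,0)-\sqrt\eta\int_0^tR_z^\Lambda(t,u)\varphi(u)\,du.$$

By Lemma 2.2, $U(t)\to R(t,0)$ in $L^1(\mathcal M)$. Thus $\mathbf E|P_0U(t)|\to r(t)$ for every $t$.

Since $\eta P_0GG^*P_0=\operatorname{Im}g$, polar decomposition gives $P_0U=(\operatorname{Im}g)^{1/2}b$, with $\|b\|_{L^2(\mathbb R\times\Omega)}\le C$. For fixed $\delta\in(0,1)$, split $P_0U=u_1+u_2$ using the multipliers $1_{\rho>\delta}$ and $1_{\rho\le\delta}$.

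By (5.2), $\|u_1\|_{L^2(\mathbb R\times\Omega)}\le C\delta^{-1/2}$. Cauchy–Schwarz for the kernel of $1_{\rho\le\delta}(\operatorname{Im}g)^{1/2}$, followed by Lemma 5.2, gives

$$\mathbf E|u_2(t)|\le C\operatorname{Tr}(1_{\rho\le\delta}\,\rho)^{1/2}\le C\delta^{1/4}$$

for almost every $t$. By Fatou's lemma, $(r-C\delta^{1/4})_+\in L^2(\mathbb R)$. Hence $\{r>\varepsilon\}$ has finite measure for each $\varepsilon>0$. As $c_f'$ is bounded, admissibility implies

$$\int_T^{T+1}|c_f'(t)|\,dt\to0\qquad(T\to\infty).\tag{6.2}$$

Suppose now that $v(t_j)\to v(0)$ in $L^2$ for some $t_j\to\infty$. Take $f=\chi\circ V''$ with $\chi\in C_c^\infty$. Then $c_f(t_j+u)\to c_f(u)$, so (6.2) shows that $c_f$ is constant on $[0,1]$. This means that $f(q(u))=f(q(0))$ almost surely for $u\in[0,1]$.

Since $\chi$ is arbitrary, $V''(q(\cdot))$ is almost surely constant on $[0,1]$. But $V''$ is a nonconstant polynomial, so $q$ is constant there as well. This contradicts $\mu(q'(0)\ne0)>0$. ∎

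### 6.3. Mixing of frequencies

With $a$ and $n$ as in Lemma 6.1, put

$$f=\frac{\eta a+\sigma^2n}{w},\qquad X=w^{1/2}gw^{1/2}.$$

Since $|n|\le\|a\|_\infty\rho$, we have $|f|\le\|a\|_\infty$. By (5.1) and (5.2),

$$\mathbf E[X^*fX]=wn,\qquad\mathbf EX^*X=\mathbf EXX^*=w\rho.$$

The definition of $f$ also gives

$$\sigma^2(f\rho-n)=\eta(a-f).\tag{6.3}$$

It follows that

$$\|[f,X]\|_2^2=2\operatorname{Tr}\big(fw(f\rho-n)\big)=\frac{2\eta}{\sigma^2}\operatorname{Tr}\big(wf(a-f)\big)\le\frac{\eta}{2\sigma^2}\operatorname{Tr}(wa^2)\le C\eta.\tag{6.4}$$

This estimate is only useful where $\rho$ is not too small, so we introduce a cutoff. The sets $\{\delta^2<\rho\le\delta\}$ with $\delta=\eta^{2^{-j}}$, $j\ge2$, are disjoint. By the pigeonhole principle, over a slowly growing range of $j$, we can choose $\delta=\delta_k$ with

$$\delta\to0,\qquad\delta\ge\eta^{1/4},\qquad\int_{\delta^2<\rho\le\delta}\frac{d\xi}{1+\xi^2}\to0.\tag{6.5}$$

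Set $F=f\,1_{\rho>\delta}$. Let $\nu$ be the spectral measure of $v$, so that $\mathbf Ev(t)v(0)=\int e^{i\lambda t}\,d\nu(\lambda)$.

**Lemma 6.3.** *For every $K>0$,*

$$\int\!\!\int_{|\xi|\le K}|F(\xi+\lambda)-F(\xi)|^2\,d\xi\,d\nu(\lambda)\to0.$$

*Proof.* The *rank* of an operator will mean the trace of its range projection. Let $\mathfrak n(T)$ be the infimum of those $\varepsilon$ for which $T=T'+T''$ with $\|T'\|\le\varepsilon$ and $\operatorname{rank}T''\le\varepsilon$. This functional is subadditive, and $\mathfrak n(T)\le\|T\|_2^{2/3}$.

Call a sequence *negligible* if $\mathfrak n(T_k)\to0$. Negligibility is preserved under multiplication by sequences bounded in operator norm or in $\|\cdot\|_2$. Write $P=1_{|\xi|\le K}$ and $Q=1-P$.

*Step 1: $P[F,g]P$ is negligible for fixed $K$.* Split the frequencies into the large, middle and small sets $\{\rho>\delta\}$, $\{\delta^2<\rho\le\delta\}$ and $\{\rho\le\delta^2\}$.

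- Blocks involving the middle set have rank tending to zero, by (6.5).
- The small–small block vanishes.
- The large–large block has squared $\|\cdot\|_2$ norm at most $C\eta/\delta^2$, by (6.4).
- By (5.2), each mixed block has squared norm at most $C\delta^{-1}\operatorname{Tr}(P1_{\rho\le\delta^2}\,\rho)\le CK\delta$.

*Step 2: passing from $g$ to its inverse.* Put

$$D=(1+\xi^2)^{1/2},\qquad B=D^{-1}(1+\zeta+v^\Lambda)D^{-1},\qquad T=DgD=(1-B)^{-1}.$$

We have $\|B\|_2\le C$ and $\|B-PBP\|_2\le CK^{-1/2}$. So $B=PBP+B'+B''$, where $\|B'\|$ and $\operatorname{rank}B''$ are at most $\varepsilon=CK^{-1/3}$. Take $K$ so large that $\varepsilon\le1/2$.

The Schur complement of $1-PBP-B'$ on the range of $P$ is $\Sigma=P-PBP-\Theta$, where

$$\Theta=PB'P+PB'Q(Q-QB'Q)^{-1}QB'P,\qquad\|\Theta\|\le2\varepsilon.$$

Both $\Sigma\,PTP$ and $PTP\,\Sigma$ differ from $P$ by operators of rank at most $\varepsilon$. Hence, up to rank $2\varepsilon$,

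$$\Sigma\,[F,PTP]\,\Sigma=[F,PBP+\Theta].$$

The left side is negligible by Step 1, because $\|\Sigma\|_2\le C(K)$. Thus $\limsup_k\mathfrak n([F,B])\le CK^{-1/3}$. Letting $K\to\infty$ shows that $[F,B]=D^{-1}[F,v^\Lambda]D^{-1}$ is negligible.

*Step 3: convergence in norm.* For each fixed $K$, the sequence $P[F,v^\Lambda]P$ is negligible and is supported on a projection of finite trace. It is bounded in $L^4(\operatorname{Tr})$, since $\operatorname{Tr}(Pv^\Lambda P)^4\le\operatorname{Tr}(P)\,\mathbf Ev(0)^4$. It therefore tends to zero in $\|\cdot\|_2$.

We may replace $v^\Lambda$ by $v$, because $\|P(v-v^\Lambda)\|_2\to0$. Finally,

$$\|P[F,v]P\|_2^2=\frac1{2\pi}\iint_{|\xi|,\,|\xi+\lambda|\le K}|F(\xi+\lambda)-F(\xi)|^2\,d\xi\,d\nu(\lambda).$$

The lemma follows, since $K$ is arbitrary, $F$ is bounded and $\nu$ is finite. ∎

### 6.4. Proof of Proposition 2.6

We show that a subsequence of $F_k$ converges to a constant in $L^2_{\rm loc}$.

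Pass to a subsequence along which $F_k$ and $F_k^2$ converge weak-$*$. By Lemma 6.3, both limits are invariant under translation by every point of $\operatorname{supp}\nu$. This support generates a dense subgroup of $\mathbb R$, since otherwise $v$ would be periodic, contrary to Lemma 6.2. Both limits are therefore constant. Write $F_k\rightharpoonup F_\infty$ and $(F_k-F_\infty)^2\rightharpoonup\kappa\ge0$.

Fix a nonzero real $\chi\in C_c^\infty$ and $K\ge1$, and put $u_k=\chi(\cdot/K)(F_k-F_\infty)$. Then $\|u_k\|_2^2\to\kappa K\|\chi\|_2^2$, while $\hat u_k\to0$ locally uniformly. By Plancherel's theorem,

$$\int\|u_k(\cdot+\lambda)-u_k\|_2^2\,d\nu(\lambda)=\int|\hat u_k(t)|^2\,\mathbf E|v(t)-v(0)|^2\,dt.$$

By Lemma 6.2, the lower limit of the right side is at least $c\kappa K$. By Lemma 6.3, the upper limit of the left side is at most $CK^{-1}\int\lambda^2d\nu$. The last integral equals $\mathbf Ev'(0)^2$ and is finite. Letting $K\to\infty$ gives $\kappa=0$, so $F_k\to F_\infty$ in $L^2_{\rm loc}$.

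By (6.3) and the definition of $F$, we have $|n-F\rho|\le C(\eta+\delta)$. Since $\rho$ is even and uniformly bounded, it follows that

$$\int_{|\xi|\le K}\xi n\,d\xi=F_\infty\int_{|\xi|\le K}\xi\rho\,d\xi+o(1)=o(1)$$

for each fixed $K$. The remaining frequencies contribute at most $CK^{-2}$, by Lemma 5.2 and the bound $|n|\le C\rho$. Hence $\operatorname{Tr}(\xi n)\to0$, which contradicts Lemma 6.1. We conclude that $h(\mu)>0$. ∎
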